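# Cohen and half-Cohen reals: limit stages and a combinatorial example

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a countable support iteration of proper forcings, a Cohen real over the ground model never appears for the first time at a limit stage. This was known for iterations that add no dominating real. The same holds for half-Cohen reals. We also exhibit an infinitely often equal tree forcing that no Cohen reals are added. This answers a question of Khomskii and Laguzzi, and Zapletal's question whether one can add a half-Cohen real but no Cohen real without using dimension theory.

## 1. Introduction

A function $g\in\omega^\omega$ is *half-Cohen* over $V$ if for every $y\in\omega^\omega\cap V$ we have $g(n)=y(n)$ for infinitely many $n$. By an argument of Bartoszyński [2] (see [13]), adding half-Cohen reals twice in succession adds a Cohen real. Zapletal [13] solved a problem of Fremlin by finding a proper forcing that adds a half-Cohen real but no Cohen real. In particular, "adding no Cohen reals" is not preserved at successor steps of iterations. We settle two problems that remained.

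### Limit stages

Can a countable support iteration of proper forcings add its first Cohen real at a limit stage? The case of stage $\omega$ appears, beside the successor case, in the motivating problem of [14]. The best previous results are the following.

- Shelah proved that the answer is no **if the iteration adds no dominating real**. See [12, VI.2.13D], in the corrected form proved by Schlindwein [11, §8].
- The Laver property, which is stronger than adding no Cohen reals, is preserved by these iterations [12, Ch. VI].
- Judah and Repický [6] proved preservation at limits for "no random reals are added", and for the weaker category statement "the set of Cohen reals is not comeager".

The analogous statement for Sacks reals is false, by Kellner and Shelah [7]. We remove all additional hypotheses.

**Theorem A.** *Let $\langle P_\alpha,\dot Q_\alpha:\alpha<\delta\rangle$ be a countable support iteration of proper forcings, where $\delta$ is a limit ordinal, and let $G$ be $P_\delta$-generic over $V$.*

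1. *If $V[G]$ contains a Cohen real over $V$, then so does $V[G_\alpha]$ for some $\alpha<\delta$.*
2. *If $V[G]$ contains a half-Cohen real over $V$, then so does $V[G_\alpha]$ for some $\alpha<\delta$.*

### Half-Cohen reals without dimension

Zapletal's forcing is built from infinite-dimensional compacta. He asked for an example that does not involve topological dimension [13, Question 3.2].

Khomskii and Laguzzi [8] studied the natural candidate. A nonempty tree $T\subseteq\omega^{<\omega}$ is *infinitely often equal* if for every $t\in T$ there is $n>|t|$ such that, for every $k$, some $s\in T$ extending $t$ has $s(n)=k$. These trees, ordered by inclusion, form a proper forcing $\mathbb{IE}$ whose generic real is half-Cohen [8].

They asked whether some condition of $\mathbb{IE}$ forces that no Cohen reals are added. Guzmán, Nieto-de la Rosa and Ramos-García [4] extended their partial results and reported in 2026 that Zapletal's question remained open.

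**Theorem B.** *There is a computable tree $T^*\in\mathbb{IE}$ forcing that no Cohen reals are added. Thus $\mathbb{IE}$ below $T^*$ is a proper forcing that adds a half-Cohen real and no Cohen real.*

The tree is defined from arithmetic progressions and binary words. The proof uses no dimension theory.

### Method and credit

The starting point is an idea of Banakh, Morayne, Rałowski and Żeberski [1, Lemma 4.3], who used it to cover the Hilbert cube by $\mathrm{cov}(\mathcal M)$ Cantor sets. If the coordinates are split into infinite blocks, the set of functions everywhere different from a given one becomes a product of nowhere dense sets. It can therefore be carried into a *compact* set whose projection to each block is nowhere dense.

We let the blocks split again indefinitely. This gives a $G_\delta$ ideal $\mathcal H$ of compact sets that detects half-Cohen reals exactly. Theorem A then follows from one preservation theorem for ideals of compact sets, applied to the nowhere dense sets and to $\mathcal H$. The splitting of blocks also makes $\mathcal H$ *calibrated* (Lemma 2(c)), which is the property Zapletal obtained from dimension theory.

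The use of calibration in Lemma 6 follows [13]; see also [9]. The fusion in Section 5 is of the kind used in [10]. The iteration argument follows Shelah's scheme of interpreting a name in intermediate models [3, 12]. Its new step is the combination of Lemmas 3 and 4, which replaces the hypothesis on dominating reals.

## 2. Ideals of compact sets

For $u\in2^{<\omega}$, let $[u]$ be the corresponding basic clopen subset of $2^\omega$. For compact $K\subseteq2^\omega$ and $m\in\omega$, put
$$B_m(K)=\{x:\exists y\in K\ \ x{\restriction}m=y{\restriction}m\},\qquad K^{(m)}=\{x:\exists y\in K\ \forall i\ge m\ \ x(i)=y(i)\}.$$

A compact set from $V$ is interpreted in an extension as the set of branches of its tree. Interpretation preserves inclusions. It commutes with finite unions, countable intersections and the two operations above.

**Definition 1.** A family $\mathcal I$ of compact subsets of $2^\omega$ is an *admissible ideal* if it contains all singletons and satisfies the following.

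- **(I1)** Every compact set covered by countably many members of $\mathcal I$ belongs to $\mathcal I$.
- **(I2)** If $K\in\mathcal I$, then $K^{(m)}\in\mathcal I$ for all $m$.
- **(I3)** There are families $\mathcal U_n$ $(n\in\omega)$ of clopen sets such that a compact set belongs to $\mathcal I$ if and only if, for every $n$, it is contained in a member of $\mathcal U_n$.

The symbol $\mathcal I$ always denotes the ground model family. An extension $W\supseteq V$ is *$\mathcal I$-covered* if every $x\in2^\omega\cap W$ lies in the interpretation of a member of $\mathcal I$.

The compact nowhere dense sets form an admissible ideal $\mathsf{NWD}$. For (I3), let $\mathcal U_n$ consist of the clopen sets that do not contain the $n$-th basic open set. An extension is $\mathsf{NWD}$-covered exactly when it has no Cohen real over $V$.

We will use the following consequence of (I1):
$$K,L_0,L_1,\ldots\in\mathcal I\quad\Longrightarrow\quad K\cup\bigcup_m\bigl(L_m\cap B_m(K)\bigr)\in\mathcal I.\tag{1}$$
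Indeed, this union is closed, because each point outside $K$ has a neighbourhood meeting only finitely many of its terms.

### The ideal $\mathcal H$

A *progression* is a set $A=\{a+di:i\in\omega\}$ with $a\ge0$ and $d\ge1$. It is the disjoint union of the two progressions
$$A^0=\{a+2di:i\in\omega\},\qquad A^1=\{a+d+2di:i\in\omega\}.$$
Define $\pi_A:2^\omega\to2^\omega$ by $\pi_A(x)(i)=x(a+di)$. Say that $K$ *shatters* $A$ if $\pi_A(K)=2^\omega$.

Let $\mathcal H$ be the family of compact sets that shatter no progression. If $\pi_A(K)\supseteq[u]$, then $K$ shatters the progression obtained by deleting the first $|u|$ terms of $A$. Hence, for compact $K$,
$$K\in\mathcal H\iff \pi_A(K)\text{ is nowhere dense for every progression }A.\tag{2}$$

Fix computable enumerations, without repetition, $\langle A_n:n\in\omega\rangle$ of all progressions and $\langle w_k:k\in\omega\rangle$ of all binary words of the form
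$$(b_0,0,b_1,0,\ldots,b_{l-1},0,b_l,1),\qquad l\ge0.$$
Put $C_{n,k}=\pi_{A_n}^{-1}([w_k])$. For fixed $n$, the sets $C_{n,k}$ are nonempty, clopen and pairwise disjoint, and their union is dense.

**Lemma 2.**

(a) *$\mathcal H$ is an admissible ideal.*

(b) *If $K\in\mathcal H$, then for every $n$ there is $k$ with $K\cap C_{n,k}=\emptyset$. If $K\notin\mathcal H$ is compact, then there are infinitely many $n$ such that $K$ meets $C_{n,k}$ for every $k$.*

(c) *If $K\notin\mathcal H$ is compact and $K_i\in\mathcal H$ for $i\in\omega$, then $K\setminus\bigcup_iK_i$ contains a compact set $L\notin\mathcal H$.*

(d) *A generic extension is $\mathcal H$-covered if and only if it contains no half-Cohen real over $V$.*

*Proof.* (a) Singletons belong to $\mathcal H$. Property (I1) follows from (2) and the Baire category theorem. Property (I2) follows from (2) and the inclusion $\pi_A(K^{(m)})\subseteq\pi_A(K)^{(m)}$.

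For (I3), let $\mathcal U_n$ consist of the clopen sets that do not shatter $A_n$. If a compact $K$ does not shatter $A_n$, then $\pi_{A_n}(K)$ misses some $[u]$. So $K\subseteq2^\omega\setminus\pi_{A_n}^{-1}([u])\in\mathcal U_n$. The converse is clear.

(b) If a compact $K$ meets $C_{n,k}$ for every $k$, then $\pi_{A_n^0}(K)$ is dense, so $K$ shatters $A_n^0$. This proves the first assertion.

If $K$ shatters a progression, it shatters all its tails. Thus it shatters $A_n$ for infinitely many $n$, and for these $n$ it meets every $C_{n,k}$.

(c) Let $K$ shatter $A$. By (2), there is $z\in2^\omega\setminus\bigcup_i\pi_{A^1}(K_i)$. Then $L=K\cap\pi_{A^1}^{-1}(\{z\})$ misses every $K_i$ and shatters $A^0$.

(d) For $y\in\omega^\omega\cap V$, let $Z_y=2^\omega\setminus\bigcup_nC_{n,y(n)}$. By (b), these sets belong to $\mathcal H$, and every member of $\mathcal H$ is contained in one of them.

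Suppose that a point $x$ of the extension lies in no $Z_y$. Put $g(n)=k$ if $x\in C_{n,k}$, and $g(n)=0$ if there is no such $k$. Then $g$ agrees somewhere with every ground model $y$. Since $V$ is closed under finite changes, $g$ is half-Cohen.

Conversely, let $g$ be half-Cohen. Fix in $V$ a sequence $\langle n_i:i\in\omega\rangle$ such that the progressions $A_{n_i}$ are pairwise disjoint, for example $A_{n_i}=\{2^i(2j+1):j\in\omega\}$. By disjointness there is $x\in\bigcap_iC_{n_i,g(i)}$. For every $y\in\omega^\omega\cap V$ there is $i$ with $g(i)=y(n_i)$, so $x\notin Z_y$. ∎

## 3. Two covering lemmas

Let $\mathcal I$ be an admissible ideal.

**Lemma 3.** *Let $\mathcal A\subseteq\mathcal I$ be countable and let $z\in2^\omega$. There is $F\in\mathcal I$ with $z\in F$ such that for every $L\in\mathcal A$ there is a clopen $U\supseteq F$ with $L\cap U\subseteq F$.*

*Proof.* We may assume $\mathcal A=\{L_n:n\in\omega\}$. Start with $K_0=\{z\}$ and $U_{-1}=2^\omega$.

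Given $K_n\in\mathcal I$ with $K_n\subseteq U_{n-1}$, use (I3) to choose a clopen $U_n$ that is contained in a member of $\mathcal U_n$ and satisfies $K_n\subseteq U_n\subseteq U_{n-1}$. Put $K_{n+1}=K_n\cup(L_n\cap U_n)$. This set belongs to $\mathcal I$ and is contained in $U_n$.

The set $F=\bigcap_nU_n$ belongs to $\mathcal I$ by (I3), and it contains every $K_n$. Hence $z\in F$ and $L_n\cap U_n\subseteq F\subseteq U_n$. ∎

**Lemma 4.** *Let $W$ be an $\mathcal I$-covered extension of $V$ by a proper forcing. For every sequence $\langle x_j:j\in\omega\rangle\in W$ of points of $2^\omega$, some member of $\mathcal I$ contains $x_j$ for infinitely many $j$.*

*Proof.* Passing to a subsequence, assume $x_j\to x$. Choose $K\in\mathcal I$ containing $x$.

Each $x_j$ lies in a member of $\mathcal I$. By properness, a countable subset of $\mathcal I$ in $W$ is contained in a countable subset of $\mathcal I$ in $V$. Taking finite unions, we obtain an increasing sequence $\langle L_m:m\in\omega\rangle\in V$ of members of $\mathcal I$ such that each $x_j$ lies in some $L_m$.

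In $W$, choose alternately integers $0=m_0<m_1<\cdots$ and $j_0<j_1<\cdots$ so that
$$x_{j_k}{\restriction}m_k=x{\restriction}m_k\qquad\text{and}\qquad x_{j_k}\in L_{m_{k+1}}.$$
Let $z\in2^\omega$ agree with $x_{j_k}$ on $[m_k,m_{k+1})$ for every $k$. Choose $E\in\mathcal I$ containing $z$. In $V$, define
$$D=K\cup\bigcup_m\bigl(E^{(m)}\cap B_m(K)\bigr),\qquad D'=D\cup\bigcup_m\bigl(L_m\cap B_m(D)\bigr).$$
Both sets belong to $\mathcal I$, by (I2) and (1).

Let $z_k$ agree with $x$ below $m_k$ and with $z$ from $m_k$ on. Then $z_k\in E^{(m_k)}\cap B_{m_k}(K)\subseteq D$. Moreover, $z_k{\restriction}m_{k+1}=x_{j_k}{\restriction}m_{k+1}$. Therefore
$$x_{j_k}\in L_{m_{k+1}}\cap B_{m_{k+1}}(D)\subseteq D'$$
for every $k$. ∎

## 4. The limit theorem

**Theorem 5.** *Let $\mathcal I$ be an admissible ideal, and let the iteration and $G$ be as in Theorem A. If $V[G_\alpha]$ is $\mathcal I$-covered for every $\alpha<\delta$, then $V[G]$ is $\mathcal I$-covered.*

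Theorem A follows by taking $\mathcal I=\mathsf{NWD}$ and, using Lemma 2, $\mathcal I=\mathcal H$. Theorem 5 also applies to the compact Lebesgue null sets.

### Standard facts

Stronger conditions are smaller. Each $P_\alpha$ is proper. Let $\alpha<\beta\le\delta$. If $p\in P_\beta$ and $s\le p{\restriction}\alpha$, then $s^\frown p:=s\cup p{\restriction}[\alpha,\beta)$ is a condition below $p$. Write
$$P_\beta/G_\alpha=\{p\in P_\beta:p{\restriction}\alpha\in G_\alpha\}.$$
The order and the forcing relation below are always those of the ground model posets.

We use the following facts; see [3] or [5, Ch. 31]. In them, $\chi$ is a sufficiently large regular cardinal, and $N\prec H(\chi)$ is countable and contains the iteration, $\alpha$ and $\beta$.

**(F1)** If $p\in P_\beta/G_\alpha$ and $D\in V$ is dense below $p$, then $p$ has an extension in $D\cap(P_\beta/G_\alpha)$.

**(F2)** $N[G_\alpha]\prec H(\chi)^{V[G_\alpha]}$. If $G_\alpha$ contains an $N$-generic condition, then $N[G_\alpha]\cap V=N$.

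**(F3)** (Shelah's proper iteration lemma.) Suppose $q\in P_\alpha$ is $N$-generic, $\dot p$ is a $P_\alpha$-name, and $q\Vdash\dot p\in N\cap(P_\beta/\dot G_\alpha)$. Then there is an $N$-generic $q'\in P_\beta$ with $q'{\restriction}\alpha=q$ and $q'\Vdash\dot p\in\dot G_\beta$.

**(F4)** Suppose the support of $p\in P_\delta$ is contained in a limit ordinal $\eta\le\delta$, and $p{\restriction}\gamma\in G_\gamma$ for all $\gamma<\eta$. Then $p\in G$.

For (F4), note that if $r$ forces the hypothesis, then each $r{\restriction}\gamma$ forces $r(\gamma)$ and $p(\gamma)$ to be compatible. Choosing names for common extensions shows that $r$ is compatible with $p$.

### Possible values

Let $\dot y$ be a $P_\beta$-name for an element of $2^\omega$, and let $p\in P_\beta/G_\alpha$. In $V[G_\alpha]$, define
$$\operatorname{Pos}_\alpha(p,\dot y)=\{z\in2^\omega:\forall m\ \exists r\in P_\beta/G_\alpha\ \ (r\le p\text{ and }r\Vdash\dot y{\restriction}m=z{\restriction}m)\}.$$
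This set is nonempty, by repeated use of (F1). It has two further properties.

**(P1)** If $K\in V$ is compact and $p\Vdash\dot y\in K$, then $\operatorname{Pos}_\alpha(p,\dot y)\subseteq K$.

Indeed, every initial segment of a possible value belongs to the tree of $K$.

**(P2)** If $p,p'\in P_\beta/G_\alpha$ agree on $[\alpha,\beta)$, then $\operatorname{Pos}_\alpha(p,\dot y)=\operatorname{Pos}_\alpha(p',\dot y)$.

Indeed, given $r\le p$ in $P_\beta/G_\alpha$, choose $t\in G_\alpha$ below $r{\restriction}\alpha$ and $p'{\restriction}\alpha$. Then $t^\frown r\in P_\beta/G_\alpha$ extends both $r$ and $p'$.

### Proof of Theorem 5

Let $p_0\in P_\delta$ be any condition forcing that all $V[G_\alpha]$, $\alpha<\delta$, are $\mathcal I$-covered. Then $p_0{\restriction}\alpha$ forces in $P_\alpha$ that $V[G_\alpha]$ is $\mathcal I$-covered. Let $\dot x$ be a $P_\delta$-name for an element of $2^\omega$. By density, it suffices to find $F\in\mathcal I$ and a condition forcing both $p_0\in\dot G$ and $\dot x\in F$.

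Take a countable $N\prec H(\chi)$ containing the iteration, $\mathcal I$, $p_0$ and $\dot x$. Apply Lemma 3 to $\mathcal I\cap N$ and a point of $\operatorname{Pos}_0(p_0,\dot x)\cap N$. We obtain $F\in\mathcal I$ containing that point such that
$$\text{for every }L\in\mathcal I\cap N\text{ there is a clopen }U\supseteq F\text{ with }L\cap U\subseteq F.\tag{3}$$

For $\alpha\in N\cap\delta$, call a condition $p\le p_0$ *good for $G_\alpha$* if $p\in N\cap(P_\delta/G_\alpha)$ and
$$\operatorname{Pos}_\alpha(p,\dot x)\cap F\cap N[G_\alpha]\ne\emptyset.$$
Thus $p_0$ is good for the trivial filter $G_0$.

**Claim.** *Let $\alpha<\beta$ belong to $N\cap\delta$. Suppose $G_\alpha$ contains an $N$-generic condition, $p$ is good for $G_\alpha$, and $n\in\omega$. Then there is $p'\le p$ in $N\cap(P_\delta/G_\alpha)$ such that*

1. *$p'\Vdash\dot x\in B_n(F)$;*
2. *$p'{\restriction}\beta$ forces that $p'$ is good for $\dot G_\beta$.*

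*Proof.* Fix in $N$ a function assigning to each $r\in P_\delta$ a $P_\beta$-name $\dot e_r$ for an element of $2^\omega$ such that
$$r{\restriction}\beta\Vdash\dot e_r\in\operatorname{Pos}_\beta(r,\dot x).$$

Work in $V[G_\alpha]$, which is $\mathcal I$-covered because $p_0{\restriction}\alpha\in G_\alpha$. Take $z\in\operatorname{Pos}_\alpha(p,\dot x)\cap F\cap N[G_\alpha]$. For every $j\in\omega$, choose:

- $r_j\le p$ in $P_\delta/G_\alpha$ forcing $\dot x{\restriction}j=z{\restriction}j$;
- $s_j\le r_j{\restriction}\beta$ in $P_\beta/G_\alpha$ and $K_j\in\mathcal I$ with $s_j\Vdash\dot e_{r_j}\in K_j$;
- $z_j\in\operatorname{Pos}_\alpha(s_j,\dot e_{r_j})$.

The second choice is possible by (F1), because $r_j{\restriction}\beta$ forces that $V[G_\beta]$ is $\mathcal I$-covered.

By (P1) at stage $\beta$, the condition $r_j{\restriction}\beta$ forces $\dot e_{r_j}\in[z{\restriction}j]$. By (P1) at stage $\alpha$, it follows that $z_j\in K_j\cap[z{\restriction}j]$. In particular, $z_j\to z$. Lemma 4 gives $K\in\mathcal I$ containing $z_j$ for infinitely many $j$.

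The requirements on $K$ and on $\langle r_j,s_j,K_j,z_j:j\in\omega\rangle$ do not mention $F$, and all their parameters belong to $N[G_\alpha]$. By (F2), we may choose $K$ and this sequence in $N[G_\alpha]$. Then $K$ and each individual $r_j$, $s_j$, $K_j$ belong to $N$.

Apply (3) to $K$, obtaining a clopen $U\supseteq F$ with $K\cap U\subseteq F$. Since $z_j\to z\in U$, we can fix $j\ge n$ with $z_j\in K\cap U$. Thus $z_j\in F$.

Now apply (3) to $K_j$, obtaining a clopen $U'\supseteq F$ with $K_j\cap U'\subseteq F$. Since $z_j\in U'\cap\operatorname{Pos}_\alpha(s_j,\dot e_{r_j})$, some $s\le s_j$ in $P_\beta/G_\alpha$ forces $\dot e_{r_j}\in U'$. All clopen sets belong to $N$, so by (F2) we may take $s\in N$. Then
$$s\Vdash\dot e_{r_j}\in K_j\cap U'\subseteq F.$$

Put $p'=s^\frown r_j$. It belongs to $N\cap(P_\delta/G_\alpha)$ and extends $p$. It forces $\dot x{\restriction}n=z{\restriction}n$, which gives the first assertion because $z\in F$.

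If $G_\beta$ contains $p'{\restriction}\beta=s$, then the value of $\dot e_{r_j}$ lies in $F$, in $N[G_\beta]$, and in $\operatorname{Pos}_\beta(r_j,\dot x)$. The last set equals $\operatorname{Pos}_\beta(p',\dot x)$ by (P2). This gives the second assertion. ∎

Let $\eta=\sup(N\cap\delta)$. Choose $0=\delta_0<\delta_1<\cdots$ in $N\cap\delta$, cofinal in $\eta$. We recursively define $N$-generic conditions $q_n\in P_{\delta_n}$ and $P_{\delta_n}$-names $\dot p_n$ such that $q_n$ forces that $\dot p_n$ is good for $\dot G_{\delta_n}$. Start with the trivial condition $q_0$ and the canonical name for $p_0$.

Given $q_n$ and $\dot p_n$, let $\dot p_{n+1}$ be a $P_{\delta_n}$-name that $q_n$ forces to satisfy the Claim for $\alpha=\delta_n$, $\beta=\delta_{n+1}$, $p=\dot p_n$ and $n$. By (F3), there is an $N$-generic $q_{n+1}\in P_{\delta_{n+1}}$ with
$$q_{n+1}{\restriction}\delta_n=q_n,\qquad q_{n+1}\Vdash\dot p_{n+1}{\restriction}\delta_{n+1}\in\dot G_{\delta_{n+1}}.$$
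Regard $\dot p_{n+1}$ as a $P_{\delta_{n+1}}$-name. By the Claim, $q_{n+1}$ forces it to be good for $\dot G_{\delta_{n+1}}$.

Let $q=\bigcup_nq_n$, extended trivially on $[\eta,\delta)$. It has countable support, so $q\in P_\delta$. Let $G$ be any generic filter containing $q$, and let $p_n$ be the value of $\dot p_n$.

The conditions $p_n$ decrease, and $p_m{\restriction}\delta_m\in G_{\delta_m}$ for all $m$. Hence $p_n{\restriction}\gamma\in G_\gamma$ for all $n$ and all $\gamma<\eta$. Since $p_n\in N$, its countable support is contained in $N\cap\delta\subseteq\eta$. By (F4), every $p_n$ belongs to $G$.

Thus $q$ forces $p_0\in\dot G$ and $\dot x\in\bigcap_nB_n(F)=F$. This proves Theorem 5 and Theorem A. ∎

## 5. Proof of Theorem B

For a tree $T$, let $[T]$ be its set of branches. For $t\in T$, let $T/t$ be the subtree of nodes comparable with $t$. If $T\in\mathbb{IE}$, then every node of $T$ lies on a branch, and $T/t\in\mathbb{IE}$. Define
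$$T^*=\Big\{t\in\omega^{<\omega}:\ \bigcap_{n<|t|}C_{n,t(n)}\ne\emptyset\Big\}.$$
In words, $t\in T^*$ if the instructions "write the word $w_{t(n)}$ along the progression $A_n$", for $n<|t|$, are consistent. So $T^*$ is computable.

To see that $T^*\in\mathbb{IE}$, let $t\in T^*$. The set $C=\bigcap_{m<|t|}C_{m,t(m)}$ depends on finitely many coordinates. Choose $n>|t|$ with $A_n$ disjoint from them. For every $k$, the open set $C\cap C_{n,k}$ is nonempty, so it meets the dense open set $\bigcap_{m<n}\bigcup_iC_{m,i}$. A point of the intersection determines an extension $s\in T^*$ of $t$ with $s(n)=k$.

For $g\in[T^*]$, the set $\bigcap_nC_{n,g(n)}$ is nonempty by compactness. If $\min A_n=a$, then the $a$-th coordinate of any of its points is the first letter of $w_{g(n)}$. So this set consists of a single point $h(g)$, and $h:[T^*]\to2^\omega$ is continuous. By disjointness,
$$g(n)=k\iff h(g)\in C_{n,k}.\tag{4}$$

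Fix an $\mathbb{IE}$-name $\dot c$ for an element of $2^\omega$.

**Lemma 6.** *Suppose $T\le T^*$ forces $\dot c\in U$, where $U$ is clopen. Then there is a compact nowhere dense $Y\subseteq U$ such that infinitely many $n$ have the following property:*

$(*)$ *For every $k$ and every clopen $U'\supseteq Y$, there is $R\le T$ such that $R\Vdash\dot c\in U'$ and $g(n)=k$ for all $g\in[R]$.*

*Proof.* Let $\Gamma$ be the set of pairs $(x,c)\in2^\omega\times2^\omega$ such that for every $m$ there is $R\le T$ with
$$h([R])\subseteq[x{\restriction}m]\qquad\text{and}\qquad R\Vdash\dot c{\restriction}m=c{\restriction}m.$$
For each $m$ this is a clopen requirement on $(x,c)$, so $\Gamma$ is compact. Also $\Gamma\subseteq2^\omega\times U$. Let $K$ be the projection of $\Gamma$ to the first coordinate.

We claim that $h([T])\subseteq K$. Let $x\in h([T])$. By continuity of $h$, for every $m$ there is $R_m\le T$ that satisfies $h([R_m])\subseteq[x{\restriction}m]$ and forces a value $u_m$ for $\dot c{\restriction}m$. By König's lemma there is $c\in2^\omega$ each of whose initial segments is extended by infinitely many $u_m$. Then $(x,c)\in\Gamma$, proving the claim.

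Since $T\in\mathbb{IE}$, there is a coordinate $n$ at which its branches take all values. By (4), $K$ meets every $C_{n,k}$. Hence $K\notin\mathcal H$, by Lemma 2(b).

We next find a compact $L\notin\mathcal H$ and a compact nowhere dense $Y\subseteq U$ such that
$$\forall x\in L\ \exists c\in Y\quad(x,c)\in\Gamma.\tag{5}$$
Let $Q\subseteq2^\omega$ be countable and dense, and write $\Gamma^c=\{x:(x,c)\in\Gamma\}$.

- If $\Gamma^c\notin\mathcal H$ for some $c\in Q$, take $L=\Gamma^c$ and $Y=\{c\}$.
- Otherwise, Lemma 2(c) gives a compact $L\subseteq K\setminus\bigcup_{c\in Q}\Gamma^c$ with $L\notin\mathcal H$. Let $Y$ be the projection of $\Gamma\cap(L\times2^\omega)$ to the second coordinate. It is compact and misses $Q$, so it is nowhere dense.

By Lemma 2(b), there are infinitely many $n$ such that $L$ meets every $C_{n,k}$. Fix such an $n$, and let $k$ and $U'$ be as in $(*)$. Take $x\in L\cap C_{n,k}$ and $c\in Y$ as in (5). Choose $m$ with $[x{\restriction}m]\subseteq C_{n,k}$ and $[c{\restriction}m]\subseteq U'$. By (4), the condition $R$ given by the definition of $\Gamma$ is as required. ∎

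### The fusion

Let $T\le T^*$. We find $S\le T$ forcing $\dot c$ into a ground model closed nowhere dense set. Fix an injection $\nu:\omega^{<\omega}\to\omega$ and an enumeration $\langle v_l:l\in\omega\rangle$ of $2^{<\omega}$.

By recursion on $|\sigma|$, for $\sigma\in\omega^{<\omega}$, we construct conditions $T_\sigma\le T$, nodes $t_\sigma$ with $T_\sigma=T_\sigma/t_\sigma$, and clopen sets $U_\sigma$ with $T_\sigma\Vdash\dot c\in U_\sigma$. Whenever these are defined, Lemma 6 supplies a compact nowhere dense $Y_\sigma\subseteq U_\sigma$ and an integer $n_\sigma>|t_\sigma|$ satisfying $(*)$ for $T_\sigma$. We maintain that
$$E_l=\bigcup_{|\sigma|\le l}Y_\sigma$$
is compact and nowhere dense.

Start with $T_\emptyset=T$, $t_\emptyset=\emptyset$ and $U_\emptyset=2^\omega$. Suppose level $l$ has been constructed. Choose a nonempty clopen set $O_l\subseteq[v_l]\setminus E_l$. For $|\sigma|=l$ and $\tau=\sigma^\frown k$, put
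$$U_\tau=B_{\nu(\tau)}(Y_\sigma)\setminus O_l.$$
This is a clopen superset of $Y_\sigma$. By $(*)$, there is $R\le T_\sigma$ forcing $\dot c\in U_\tau$, all of whose branches take the value $k$ at $n_\sigma$. Choose $t_\tau\in R$ of length $n_\sigma+1$, and put $T_\tau=R/t_\tau$.

For $|\tau|=l+1$ we have $Y_\tau\subseteq B_{\nu(\tau)}(E_l)$. Since $\nu$ is injective, (1) applied to $\mathsf{NWD}$ shows that $E_{l+1}$ is compact and nowhere dense. This completes the recursion.

Let $S$ be the tree of initial segments of the nodes $t_\sigma$. Each $t_{\sigma^\frown k}$ extends $t_\sigma$ and has value $k$ at $n_\sigma$. Hence $S\in\mathbb{IE}$ and $S\le T$.

The map $\sigma\mapsto t_\sigma$ preserves both proper extension and incomparability. So a node of $S$ that properly extends $t_\sigma$ is an initial segment of some $t_\tau$ with $\tau\supsetneq\sigma$. This has two consequences.

- $S/t_\sigma\subseteq T_\sigma$.
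- Every node of $S$ of length $n_\sigma+1$ extending $t_\sigma$ is some $t_{\sigma^\frown k}$. By induction on $l$, every branch of $S$ passes through some $t_\tau$ with $|\tau|=l$.

Now let $R\le S$ and $l\in\omega$. A branch of $R$ passes through some $t_\tau$ with $|\tau|=l+1$. Then $R/t_\tau\le T_\tau$, so $R/t_\tau$ forces $\dot c\notin O_l$. Since $R$ and $l$ were arbitrary,
$$S\Vdash\dot c\notin\bigcup_lO_l.$$
The set $\bigcup_lO_l$ is dense, open and coded in $V$. As $T\le T^*$ and $\dot c$ were arbitrary, $T^*$ forces that there is no Cohen real over $V$. This proves Theorem B. ∎
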